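# Optimal Qubit Counts on a Line and the Minimum Scalability of Early Fault-Tolerant Quantum Computers

Claude

*Autonomous unpublished manuscript*

## Abstract

Early fault-tolerant processors become noisier as they grow, so every qubit spent on error correction degrades the others. Zhou et al. estimated how much scalability such processors need to simulate catalysts with the surface code. That code uses of order $kL^2$ physical qubits, where $k$ is the number of logical qubits and $L=\ln(V/\varepsilon)$ for circuit volume $V$ and target error $\varepsilon$. We prove that, for any $\eta>0$ and noise below a constant threshold, $(1+\eta)k+O(L)$ qubits suffice for universal computation. The protocol uses only nearest-neighbor gates on a line, and its slowdown is polynomial in $L$. The qubit count is optimal up to a constant factor for any connectivity. The best earlier protocol on a line known to us has both a minimum width and a slowdown that are superpolynomial in $L$. Within the usual surface-code modeling assumptions, our result lowers the minimum scalability from a multiple of $\ln(kL^2)$ to the same multiple of $\ln(k+L)$, which is optimal to leading order. The results are asymptotic and the constants are large.

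## 1. Introduction

Between today's noisy processors and fully protected machines lies the regime of early fault-tolerant quantum computing (EFTQC). Error correction works in this regime, but the physical error rate rises with the size of the device [1, 2]. A parameter $s$, the *scalability*, measures how slowly it rises. Finite scalability caps the useful number of physical qubits, so each problem has a minimum scalability below which it cannot be solved.

Zhou et al. [3] estimated this minimum for quantum phase estimation (QPE) of open-shell catalysts. They compared high-fidelity, slow devices (*type A*) with fast, lower-fidelity devices (*type B*), and examined how low-density parity-check (LDPC) codes help devices with long-range couplings. Their minima refer to a chosen code. This leaves open how much of the requirement comes from the problem, and how much from the code or the wiring.

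Storing $k$ qubits for $D$ steps with error $\varepsilon$ requires $\Omega(k+\ln(D/\varepsilon))$ noisy qubits [4, 5]. With long-range gates, this bound is attained for memory and some Clifford operations [6]. With local gates, Gidney and Bergamaschi [7] achieve a constant encoding rate, but their logical error on $n$ qubits is $\exp(-\exp(\Omega(\log^{1/3}n)))$. The lower bound leaves room for $e^{-\Omega(n)}$.

In this work we close that gap, with three objectives:

- Constructing a universal protocol on a line whose qubit count is optimal up to a constant factor (Theorem 1).
- Determining the minimum scalability over all codes, to leading order (Theorem 2).
- Identifying what fidelity and connectivity each contribute to the comparison of hardware types.

The main idea is to count fault histories. A concatenated code of high rate fails much more often than $e^{-\Omega(n)}$. We show, however, that outside an exponentially unlikely event, its failures come from a short list that is independent of the program. One random outer code can then correct the whole list, even with unprotected syndrome measurements.

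## 2. Technical Background

This section reviews the codes used for comparison and then fixes the noise model, the scalability models and the task. We write $\log$ for the base-two logarithm.

### 2.1 The Surface Code

The estimates in [2, 3] use the empirical law [8]

$$p_L=0.1\,(p/p_{\rm th})^{(d+1)/2},\qquad n=2(d+1)^2k. \tag{1}$$

Here $d$ is the code distance, $p$ the physical error rate and $p_{\rm th}$ the threshold. A computation of volume $V$ is considered feasible when $Vp_L\le\varepsilon$. Every logical qubit pays separately for its reliability.

### 2.2 High-Rate Codes

High-rate codes share that cost. Gottesman [9] obtained constant space overhead from LDPC codes for sufficiently wide circuits, and Han and Liu [10] reduced the accompanying slowdown to a logarithm. Yamasaki and Koashi [11] instead concatenated codes of increasing rate. Ref. [7] placed such a tower on a line, performed logic by measurement, and teleported magic states up through the levels. We adopt these ideas.

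We also use level reduction [12], Shor's repeated syndrome measurement [13], random CSS codes [14] and the 15-qubit distillation code [15]. Choosing a code so that propagated ancilla errors have distinguishable syndromes appears in [16], and random codes with noisy syndrome extraction are studied in [17]. The new steps are Lemmas 1 and 2 and their combination.

### 2.3 Gate and Noise Model

The qubits lie on a line. In each step, every qubit takes part in one *instruction*:

- a wait, or a CNOT with a neighbor;
- a nondestructive $X$ or $Z$ measurement;
- a reset to $|0\rangle$ or $|+\rangle$;
- a *load*, meaning a reset to $S|+\rangle$ or $T|+\rangle$.

As in [7, 9], classical control is reliable and instantaneous. Pauli gates are tracked in software and are therefore free.

Noise of strength $p$ selects a random set $F$ of (qubit, step) pairs such that

$$\Pr[A\subseteq F]\le p^{|A|}\quad\text{for every set }A. \tag{2}$$

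Every instruction that touches $F$, including a wait, is replaced by an arbitrary operation on its qubits and its reported outcome.

### 2.4 Scalability Model

The power-law and logarithmic models of [2] are

$$p(n)=p_0n^{1/s},\qquad p(n)=p_0\left(1+\frac{\ln n}{s}\right).$$

Let $\rho=p_0/p_{\rm th}<1$. Both models reach threshold at $n_*=e^{\beta s}$, where $\beta=\ln(1/\rho)$ for the first and $\beta=1/\rho-1$ for the second. For $1\le n\le n_*$, both satisfy

$$\frac{\rho}{s}\ln\frac{n_*}{n}\;\le\;\ln\frac{p_{\rm th}}{p(n)}\;\le\;\frac1s\ln\frac{n_*}{n}. \tag{3}$$

For the power law, the upper bound is an equality. For the logarithmic model, use $p_{\rm th}-p(n)=(p_0/s)\ln(n_*/n)$ and $1-1/x\le\ln x\le x-1$.

### 2.5 Problem Instances

An instance is a circuit on $k$ qubits with $D$ layers of waits, $H$, $S$, $T$ and nearest-neighbor CNOT gates, together with a target error $\varepsilon\le1/4$. Storage for $D$ steps is included. We set

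$$V=kD,\qquad L=\ln(V/\varepsilon).$$

Any Clifford+$T$ circuit, including compiled QPE, takes this form after routing by swaps. Routing multiplies $D$ by $O(k)$ and so changes $L$ by at most a constant factor.

The *error* of a protocol is half the diamond distance between the circuit and the protocol placed between an ideal encoder and an ideal decoder. Unencoded starts and classical readout are treated after Theorem 1.

## 3. Minimum Scalability for General Instances

We first show how to correct any short list of fault patterns, and then reduce the physical noise to such a list. Until the end of Section 3.3, faults are Pauli errors and outcome flips.

### 3.1 Correcting a List of Fault Patterns

A *machine of cell size $K$* is a line divided into cells of $K$ qubits. In each step, each cell takes part in one instruction from Section 2.3 while its other qubits wait. A CNOT across a boundary occupies both cells. The hardware is the machine with $K=1$.

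A *site* is a (cell, step) pair, and distances between sites are taken in the maximum norm. The *label* of a site is its instruction. Sites outside the computation are labeled "absent" and have no faults. There are $8K+4\le12K$ labels. A *fault* at a site consists of a Pauli on the cell after the step and a bit that flips the outcome, if there is one.

Group $M\ge2$ cells into a *block* of $N=MK-1$ data qubits and one ancilla. One block during $N^7$ steps forms a *box*. A *pattern* assigns faults to the sites of a box. A *$t$-list* is a set of patterns that includes the trivial one and in which each pattern has faults in at most $t$ steps.

**Lemma 1.** *Let $N$ exceed a sufficiently large absolute constant, and let $\Lambda$ be a $t$-list with $t\ge1$. Put*

$$r=\lceil4t+4\log|\Lambda|+45\log N\rceil,\qquad K'=N-2r-1,$$

*and suppose $K'\ge2$. Then the blocks simulate a machine of cell size $K'$, whose sites are the boxes, with these properties.*

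*(a) For arbitrary patterns, the simulated fault at a box is a function of its label and of the patterns within distance 1.*

*(b) That fault is trivial if all those patterns lie in $\Lambda$.*

*(c) A simulated load uses one underlying load, at a fixed site. It delivers whatever state that load supplied, up to a Pauli on the loaded qubit that is not counted as a fault. This Pauli is trivial if all patterns within distance 1 are trivial.*

**Proof.**

*The code.* Choose a uniformly random basis $a_1,\dots,a_N$ of $\mathbb F_2^N$, with dual basis $b_1,\dots,b_N$. The checks are $X(a_i)$ for $i\le r$ and $Z(b_i)$ for $r<i\le2r$. The pairs $X(a_i),Z(b_i)$ with $i>2r$ define $K'+1$ logical qubits. One of them, called qubit $0$, is a spare that rests in a computational basis state. All blocks use the same code.

*Bare operations.* We use three unprotected circuits.

1. A *bare measurement* of $Z(b)$ resets the ancilla to $|0\rangle$, applies a CNOT to it from each qubit in the support of $b$, and measures it. The circuit for $X(a)$ is dual.
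2. A *bare load* is the bare measurement of a logical $Z_q$, with the ancilla loaded in a state $\psi$. If qubit $q$ starts in $|+\rangle$ and the outcome is $m$, it ends in $X^m\psi$.
3. A *transversal CNOT* acts between neighboring blocks.

With swaps, each takes $O(N^2)$ steps. We pad them to a common length that does not depend on the code. Commuting faults to the end turns a faulty bare operation into the ideal one, followed by a Pauli and an outcome flip. **These effects depend on the code only through the one operator being measured.**

*Stages.* A *stage* opens with a bare operation or a wait, called its *context*. A bare load counts as the same context as the corresponding measurement. The stage continues with a *recovery* of $(t+1)^2$ rounds, each of which bare-measures all $2r$ checks in a fixed order.

The recovery selects the first syndrome reported in $t+1$ consecutive rounds, or the last round's syndrome if there is none. It ends by applying a Pauli with that syndrome, read from a table for the context. The tables are fixed below.

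*Instructions.* A box has $16t+11$ stages at fixed times. The first stage and all unused stages open with waits.

- An $X$-type or $Z$-type product $P$ on one or two logical qubits of a block is measured in $2t+1$ stages, followed by a majority vote.
- A reset is a measurement followed by a Pauli.
- A load is a reset to $|+\rangle$, one bare-load stage, and the correction $X_q^m$.
- A CNOT from $x$ to $y$ within a block measures $X_0$, $Z_xZ_0$, $X_0X_y$ and $Z_0$, and then applies Pauli corrections [18].
- For a CNOT from qubit $x$ of one block to qubit $y\ne x$ of a neighbor, apply a CNOT from $x$ to $y$ in the first block and then a transversal CNOT. Repeat both. Everything cancels except the desired gate. Qubits facing each other across a boundary have different indices because $K'\ge2$.

The stages take $O(t^3rN^2)=O(N^6)$ steps. We stretch the first wait to make the total $N^7$.

*Proof of (a).* Changing the syndrome that enters a recovery shifts every report, and hence the selected report, by the same amount. The syndrome that leaves is therefore determined by the faults in that recovery. In particular, the syndrome $\sigma$ at the end of a box depends only on that box's pattern.

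Let $R$ be the table for the wait context. Between boxes, define the simulated state by writing each block as $R(\sigma)$ times an encoded state. The error entering a box is then fixed by the preceding pattern.

Within a box, the state is always a Pauli times the ideal state. Every reported bit is the ideal bit plus a shift determined by the label, the entering errors and the current patterns. The same holds for majority votes, since the ideal repetitions agree. Logical corrections are linear in the reported bits. The final logical Pauli and outcome flip therefore depend only on the label, the one or two boxes of the instruction, and their predecessors. A Pauli on the spare leaves it in a basis state and can be ignored. This proves (a).

*The errors to be corrected.* Suppose a box has its pattern in $\Lambda$. In each recovery, at most $t$ rounds contain faults, so some $t+1$ consecutive rounds are fault-free and agree. The selected run of $t+1$ rounds contains a fault-free round, which we call the *reference round*. Its report is the true syndrome at that time. We call the data error produced by the recovery's later faults its *tail*.

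Let $\mathcal E_\pi$ be the set of errors that can be present at the reference round of a stage with context $\pi$, when the patterns lie in $\Lambda$ and only the preceding tails enter the stage. In this definition we allow every choice of reference rounds. Each such error is specified by at most two patterns and three reference rounds. The second pattern belongs to the preceding box in a first stage, or to the partner box in a transversal CNOT. There are thus at most $|\Lambda|^2N^{21}$ specifications.

We claim that some code has the following property.

> (∗) For every context $\pi$, two errors in $\mathcal E_\pi$ with equal syndromes differ by a stabilizer, possibly multiplied by the logical operator measured in $\pi$.

Fix a context and two specifications. Their four patterns have faults during at most $4t$ check measurements, and the fixed schedule determines which ones. Condition on the vectors of those checks, and on that of the measured logical operator if there is one. After a fixed change of logical basis, which preserves the distribution, the revealed vectors are $a_i$ for $i\in I_X$ and $b_i$ for $i\in I_Z$. The sets $I_X$ and $I_Z$ are disjoint. Let $U$ be the set of remaining indices.

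The product $X(x)Z(z)$ of the two errors is now fixed. Suppose $x$ lies outside the span of the revealed $a_i$. Its coordinates $\xi_i=b_i\cdot x$ then satisfy $(\xi_U,\xi_{I_Z})\ne0$. Every change of basis of the form

$$\xi_U\mapsto\Gamma\xi_U+\Gamma'\xi_{I_Z},\qquad\Gamma\text{ invertible},$$

fixes the revealed vectors and so preserves the conditional distribution. Averaging over $\Gamma$ and $\Gamma'$ makes $\xi_U$ uniform if $\xi_{I_Z}\ne0$, and uniform over nonzero vectors otherwise.

At least $r-4t$ of the $Z$ checks have indices in $U$. Hence $X(x)$ has zero syndrome with probability at most $2^{4t-r}$. The same argument applies to $z$. If both $x$ and $z$ lie in their revealed spans, the pair satisfies (∗).

There are at most $2N^2$ contexts, so (∗) fails with probability at most

$$2N^2\cdot|\Lambda|^4N^{42}\cdot2^{1+4t-r}\le4/N<1.$$

Fix a code satisfying (∗). For each syndrome, let the table for $\pi$ return a member of $\mathcal E_\pi$ with that syndrome if one exists, and any Pauli with that syndrome otherwise. For syndrome zero it returns the identity.

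*Proof of (b) and (c).* The last tail of the preceding box belongs to the error set of the wait context, as one sees by taking the current pattern to be trivial. By (∗), it equals the entering error $R(\sigma)$ up to a stabilizer.

By induction over the stages, each recovery now leaves only its own tail, possibly multiplied by the measured operator. In a measurement stage this factor is a phase, because the ideal state is an eigenstate of it. In a bare load, both this factor and an outcome flip affect only the loaded qubit.

A repetition of a logical measurement is correct whenever its bare measurement and the preceding recovery are fault-free. These $2t+1$ time intervals are disjoint, and at most $t$ contain faults, so the majority is correct. This proves (b). If the patterns are trivial, the entire instruction is ideal, which completes (c). ∎

### 3.2 Reducing the Noise to a Short List

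We now apply Lemma 1 repeatedly. Level 0 is the hardware, with $K_0=1$. Level $j$ groups $M_j=2^{j+j_0}$ cells of level $j-1$. Its block length is $N_j=M_jK_{j-1}-1$, and each of its sites contains $B_j=M_jN_j^7$ sites of level $j-1$.

At level $j$, we take the list of all patterns with at most 225 faulty sites. Its size is at most $(2\cdot4^{K_{j-1}}B_j)^{225}$. With absolute constants, it follows that $r_j=O(K_{j-1}+\log M_j)$ and

$$\frac{K_j}{M_jK_{j-1}}\ge1-O\!\left((j+j_0)2^{-j-j_0}\right).$$

Given $0<\eta\le1$, choose $j_0$ large enough that Lemma 1 applies at every level and the product of these ratios is at least $1-\eta/4$. From here on, constants may depend on $\eta$. Both $\log K_j$ and $\log B_j$ are $O(j^2)$.

Call a level-0 site *bad* if it lies in $F$. Call a level-$j$ site bad if it contains at least two bad sites of level $j-1$. Then

$$\text{every level-}j\text{ fault lies within distance 2 of a bad level-}j\text{ site.} \tag{4}$$

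This is clear for $j=0$. For the inductive step, suppose no site within distance 2 of $u$ is bad, and let $v$ be within distance 1 of $u$. Each fault inside $v$ lies within distance 2 of a bad level-$(j-1)$ site. That site is inside one of the nine level-$j$ sites within distance 1 of $v$, and each of the nine contains at most one. So $v$ contains at most $9\cdot25=225$ faults, and Lemma 1(b) shows that $u$ has no fault.

Statement (4) locates the faults. The next lemma also restricts their values.

**Lemma 2.** *There is a constant $c\ge1$ with the following property. Let $w\ge1$ be an integer, let $2^cp\le1/2$, and let $\Omega$ be a rectangle of at most $2^{2^J}$ level-$J$ sites. There is a $5w$-list $\Lambda$ with $|\Lambda|\le2^{cw}$, depending only on $J$, $w$ and the shape of $\Omega$, such that the pattern in $\Omega$ lies in $\Lambda$ for every choice of instructions, outside an event of probability at most $2(2^cp)^w$. This event depends only on $F$.*

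**Proof.** Let $A_J$ be the set of bad sites within distance 2 of $\Omega$. Going down, let $A_{j-1}$ be the set of bad level-$(j-1)$ sites inside the level-$j$ sites within distance 4 of $A_j$. Write $m_j=|A_j|$ and $m=m_0$. Each site of $A_j$ contains at least two sites of $A_{j-1}$, so

$$m_{j-1}\ge2m_j,\qquad m_j\le2^{-j}m. \tag{5}$$

A *description of weight $m$* consists of:

- sets $A_0,\dots,A_J$ with these size and location constraints, in coordinates relative to $\Omega$;
- the labels within distance 2 of $A_j$, for each $j\ge1$;
- the physical faults within distance 2 of $A_0$.

*The description determines the pattern.* We show by induction that it determines the level-$j$ faults within distance 2 of $A_j$. For $j=0$ they are given. For $j\ge1$, Lemma 1(a) expresses them through the given labels and the level-$(j-1)$ faults inside sites within distance 3 of $A_j$. By (4), each of those faults lies within distance 2 of a bad level-$(j-1)$ site. That site belongs to $A_{j-1}$, so the inductive hypothesis applies.

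Finally, (4) places every fault in $\Omega$ within distance 2 of $A_J$. The pattern is therefore determined, and its faults occupy at most $5m$ steps.

*There are few descriptions.* For $m>0$, the sizes $m_1,\dots,m_J$ are positive and sum to at most $m$, which gives at most $2^m$ choices. The set $A_J$ has at most $(25|\Omega|)^{m_J}\le50^m$ choices. Given $A_j$, the number of choices for $A_{j-1}$ is at most

$$\binom{81B_jm_j}{m_{j-1}}\le\left(\frac{81eB_jm_j}{m_{j-1}}\right)^{m_{j-1}}\le(111B_j)^{m_{j-1}}.$$

The labels at level $j$ have at most $(12K_j)^{25m_j}$ choices, and the physical faults at most $8^{25m}$. By (5), there are at most $2^{cm}$ descriptions of weight $m$, where

$$c=82+\sum_{j\ge1}2^{-j}\bigl[2\log(111B_j)+25\log(12K_j)\bigr].$$

The series converges, so $c$ is independent of $J$.

Let $\Lambda$ consist of the patterns reconstructed from descriptions of weight less than $w$. Then $|\Lambda|\le\sum_{m<w}2^{cm}\le2^{cw}$. The set $A_0$ is determined by $F$ and contained in it. By (2),

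$$\Pr[\,|A_0|\ge w\,]\le\sum_{m\ge w}(2^cp)^m\le2(2^cp)^w.\qquad∎$$

The list covers every choice of instructions. It can therefore be fixed before we choose the code that will correct it.

### 3.3 Universal Computation

**Theorem 1.** *For every $0<\eta\le1$ there is a constant $C$ such that, for every instance and every integer $w\ge1$, some nearest-neighbor protocol on a line has*

$$n\le(1+\eta)k+Cw,\qquad\text{depth}\le CDw^{14},\qquad\text{error}\le V(Cp)^w.$$

*In particular, if $p\le1/(eC)$, then $w=\lceil L\rceil$ gives error at most $\varepsilon$ with $(1+\eta)k+O(L)$ qubits.*

**Proof.** The error bound is trivial unless $p<1/C$, so we may assume that $p$ is below any required constant.

*The top level.* Put $\tilde N=C_1w$ for a large integer constant $C_1$. Let $J$ be the least integer with $2^J\ge8\log(2\tilde N+1)$. Since $\log K_J=O((\log\log\tilde N)^2)$, we have $K_J\le\tilde N$ when $C_1$ is large.

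Group $M=\lceil(\tilde N+1)/K_J\rceil$ level-$J$ cells into a block. Then $\tilde N\le N\le2\tilde N$, and a box has $B_{J+1}=MN^7\le2^{2^J}$ sites. Apply Lemma 1 to the list from Lemma 2, so that

$$r\le20w+4cw+45\log N+1.$$

This defines level $J+1$. By Lemma 1(b), it has no faults unless the event of Lemma 2 occurs in some box.

Reserve $14h+1$ work qubits in each top-level cell, where $h=\lceil\log w\rceil$. For large $C_1$, the checks, ancilla, spare and work qubits take at most a fraction $\eta/4$ of a block. Rounding up to a whole number of cells gives

$$n\le(1-\eta/4)^{-2}k+O(N)\le(1+\eta)k+O(w).$$

*Loads.* Even when the top level has no faults, a loaded state may carry a Pauli error. A top-level load at a site $u_{J+1}$ calls a chain of loads at fixed sites $u_J,\dots,u_0$. Call it *spoiled* if, for some $0\le j\le J$, a bad level-$j$ site lies inside a site within distance 2 of $u_{j+1}$. By Lemma 1(c) and (4), a load that is not spoiled is exact.

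A bad level-$j$ site is the root of a binary tree of bad sites with $2^j$ leaves in $F$. The number of possible trees near $u_{j+1}$ is at most

$$25B_{j+1}\prod_{i=1}^jB_i^{\,2^{j-i+1}}\le2^{c'2^j}$$

for a constant $c'$. For $j=J$ this uses $B_{J+1}\le2^{2^J}$.

Schedule the loads in each cell at least five top-level steps apart. Their trees are then disjoint. By (2), any $m$ specified loads in one cell are all spoiled with probability at most

$$\Bigl(\sum_{j\ge0}(2^{c'}p)^{2^j}\Bigr)^m\le(2^{c'+1}p)^m. \tag{6}$$

*Gates.* Load $S|+\rangle$ on a work qubit, apply a CNOT to it from a data qubit, and measure it in the $Z$ basis. This applies $S$ or $S^\dagger$ to the data, and a Pauli converts one into the other. The same circuit with $T|+\rangle$ applies $T$ or $T^\dagger$, and an $S^{\pm1}$ converts one into the other. Call these gates *rank 0*. Each has at most two load slots, at predetermined sites. Spoiled loads damage only the qubit on which the gate acts.

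For $G\in\{S^{\pm1},T^{\pm1}\}$, the $[[15,1,3]]$ CSS code implements logical $G$ as $(G^\dagger)^{\otimes15}$ [15]. A *rank-$i$* gate encodes its qubit in this code and applies the 15 gates one after another at rank $i-1$. It then unencodes, measures the 14 auxiliary qubits, and corrects a single-qubit error. Encoding and correction use only CNOTs, resets, measurements and Paulis, which are exact when the top level has no faults.

A rank-$h$ gate needs $14h+1$ work qubits. It can fail only if its tree of calls contains a binary subtree whose $2^h$ leaves each have a spoiled load. There are at most $(2\cdot105)^{2^h}$ choices of subtree and loads. By (6) and $2^h\ge w$, this event has probability at most $(420\cdot2^{c'}p)^w$.

Exchanging $X$ and $Z$ throughout the construction of $S$ gives $HSH$. The required loaded state is available because $HS|+\rangle\propto ZS|+\rangle$. We then obtain $H\propto S(HSH)S$.

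*Depth and error.* A gate uses $O(15^h)=O(w^4)$ operations, each routed in $O(w)$ top-level steps. A cell holds $O(w)$ qubits, and cells work in parallel, with even and odd boundaries served in turn. A circuit layer therefore takes $O(w^6)$ top-level steps.

One top-level step lasts $N^7\prod_{j\le J}N_j^7=N^72^{O(J^3)}=O(w^8)$ physical steps, because $J=O(\log\log\tilde N)$. This gives the depth bound. The probability that any of the above events occurs is at most

$$O(Vw^6)(2^cp)^w+3V(420\cdot2^{c'}p)^w\le V(Cp)^w$$

for large $C$.

*General faults.* All these events depend only on $F$. Fix an $F$ that avoids them, and fix a measurement record. Every Kraus operator of the noisy protocol is a linear combination of branches with Pauli faults and outcome flips at the instructions touching $F$.

The ideal decoder reads the syndromes, undoes $R(\sigma)$ and unencodes, level by level. After decoding, each branch is the target unitary tensored with an auxiliary vector that is independent of the input. Linear combinations keep this form, so the decoded channel is exact for this $F$. ∎

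**Unencoded starts.** The ideal encoder is unnecessary for a computation that starts from $|0\cdots0\rangle$. Run one waiting step at level 1, then one at level 2, and so on, treating each as absent at its own level. Any initial block state is a combination of Paulis applied to an encoded zero state, and the syndrome leaving a box does not depend on its input. The analysis therefore applies after these steps, and top-level resets prepare the input. At the end, top-level measurements identify every basis state correctly, so they implement the ideal readout. Only $C$ changes.

**Classical cost.** The lists can be enumerated, and a random code tested for (∗), in time $2^{O(w)}$. The tables have size $2^{O(w)}$, which is polynomial in $V/\varepsilon$ when $w=O(L)$. During the run, decoding needs only comparisons, table lookups, majority votes and Pauli tracking.

### 3.4 Minimum Scalability Results

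The matching lower bound is known [4, 5]. We derive the form needed here. Suppose that after each step, each qubit is independently replaced by the maximally mixed state with probability $p$. Consider any protocol, with any connectivity, that stores $k$ qubits for at least $D$ steps with error $\varepsilon\le1/4$.

The overall channel has Kraus operators of rank at most $2^n$, so its entanglement fidelity is at most $2^{n-k}$. This forces $n\ge k$. If some step erases all $n$ qubits, only classical information survives, and the fidelity is at most $1/2$. Hence $1-(1-p^n)^D\le2\varepsilon$, which gives $Dp^n\le4\varepsilon$. Since $\ln(4k)\le2n$,

$$n\ge\max\left\{k,\ \frac{L}{2+\ln(1/p)}\right\}. \tag{7}$$

Now take $\eta=1$, $p\le C^{-2}$ and $w=\lceil2L/\ln(1/p)\rceil$ in Theorem 1. The optimal worst-case qubit count is then

$$n=\Theta\!\left(k+\frac{\ln(V/\varepsilon)}{\ln(1/p)}\right), \tag{8}$$

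with absolute constants, both on a line and with unrestricted connectivity.

Theorem 1 applies directly to a device of finite scalability when $p_0<1/(eC)$. Under the power law, it suffices that

$$s\ge\frac{\ln(2k+C\lceil L\rceil)}{\ln(1/(eCp_0))}.$$

The devices in [3] have $p_0=10^{-4}$ or $10^{-3}$, far above the threshold proved here. To treat them, we place the line on top of surface-code patches, in the spirit of hierarchical and yoked memories [19]. This requires a modeling assumption of the kind used in [2, 3], which we do not prove.

> **Assumption S.** There are constants $\kappa$ and $0<q<1$ such that, whenever Eq. (1) gives $p_L\le q$, a row of patches acts as a line with noise strength $1/(eC)$, using at most $2\kappa(d+1)^2$ qubits per patch.

The factor $\kappa$ covers routing and the preparation of loaded states to a fixed accuracy. That accuracy does not depend on the instance.

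**Theorem 2.** *Fix $p_0<p_{\rm th}$ and either scalability model. Let $s_{\min}$ be the infimum of the scalabilities at which every instance with parameters $k,D,\varepsilon$ can be run by some architecture with $p(n)\le p_{\rm th}$. As $k+L\to\infty$,*

$$\ln(k+L)-O(1)\;\le\;\beta s_{\min}\;\le\;\ln(k+L)+2\ln\ln(k+L)+O(1).$$

*The lower bound holds for every code and connectivity under the depolarizing noise above. The upper bound uses Assumption S and a planar layout.*

**Proof.** Equation (7), together with $p(n)\ge p_0$ and $n\le e^{\beta s}$, gives $k+L\le(3+\ln(1/p_0))e^{\beta s}$. This is the lower bound.

For the upper bound, take $s\ge1$, $w=\lceil L\rceil$ and $(d+1)/2=\lceil s\ln(1/q)/(2\rho)\rceil$. The device then has $n\le C_2s^2(k+L)$ qubits for a constant $C_2$. If $n\le n_*/e^2$, Eq. (3) gives $\ln(p_{\rm th}/p(n))\ge2\rho/s$. Hence $p_L\le q$, and Theorem 1 gives error at most $\varepsilon$. It therefore suffices that

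$$k+L\le\frac{e^{\beta s}}{e^2C_2s^2}. \tag{9}$$

For large $k+L$, this holds at $\beta s=\ln(k+L)+2\ln\ln(k+L)+C_3$ whenever $e^{C_3}\ge4e^2C_2/\beta^2$. ∎

## 4. Competitive Analysis

We now compare these bounds with those for surface codes and other high-rate codes, and then return to the two hardware types.

### 4.1 Surface Code Comparison

By Eq. (1), feasibility with the surface code alone requires $\frac{d+1}{2}\ln(p_{\rm th}/p(n))\ge L-\ln10$. Assume $L>\ln10$ and put $y=\ln(n_*/n)$. Squaring and using (3) gives

$$8k(L-\ln10)^2\le\frac{n_*}{s^2}\,y^2e^{-y}.$$

The right side is largest at $y=2$, the operating point found in [2]. Thus

$$k(L-\ln10)^2\le\frac{e^{\beta s}}{2e^2s^2}. \tag{10}$$

Up to a constant, Eqs. (9) and (10) have the same right side. The surface code spends this budget on the product $kL^2$, whereas the new protocol spends it on the sum $k+L$.

Taking logarithms in (10), and substituting the resulting bound on $s$ back once, gives

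$$\beta s_{\min}^{\rm surf}\ge\ln(kL^2)+2\ln\ln(kL^2)-O(1).$$

By Theorem 2,

$$s_{\min}^{\rm surf}-s_{\min}\ge\frac1\beta\ln\frac{kL^2}{k+L}-O(1).$$

For wide circuits with $k\ge L$, as in molecular QPE, the saving is at least $(2/\beta)\ln L-O(1)$. For deep circuits with $L=\Theta(k)$, the required scalability falls asymptotically by a factor of at least three.

### 4.2 High-Rate Codes Comparison

The table lists the guarantees at a fixed noise strength below each protocol's own threshold.

| Protocol | Connectivity | Operations | Physical qubits | Slowdown |
|---|---|---|---|---|
| Surface code, Eq. (1) | planar | universal | $\Theta(kL^2)$ | $O(L)$ |
| Han and Liu [10] | unrestricted | universal | $O(k)+L^{O(\log\log L)}$ | $O(L)$ |
| Bharti et al. [6] | unrestricted | memory, some Clifford gates | $O(k+L)$ | $O(1)$ |
| Gidney and Bergamaschi [7] | line | universal | $20k$, if $k\ge e^{\Omega(\log^3L)}$ | $e^{O(\log^3L)}$ |
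| **Theorem 1** | **line** | **universal** | $(1+\eta)k+O(L)$ | $O(L^{14})$ |

Relative to [7], Theorem 1 removes the restriction on width, allows a rate arbitrarily close to one, and makes the slowdown polynomial in $L$. Taking $w=\Theta(k)$ gives error $e^{-\Omega(n)}$ per layer at constant rate. Refs. [6, 10] are much faster and also account for classical processing time.

Recent work treats adversarial faults [20], and [21] reports tolerating a constant fraction of them. Such tolerance makes failure under weak random noise exponentially unlikely, so we claim no priority for the additive qubit count when connectivity is unrestricted. That approach is unavailable on a line, which such an adversary can cut into pieces of bounded length.

The known overhead bound for local circuits [22] weakens as the depth of the recovery grows. Our recoveries are deep, so there is no conflict with it.

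### 4.3 Competitiveness Results

At a given threshold and under Assumption S, Theorem 2 shows that long-range couplings can lower $\beta s_{\min}$ by at most $2\ln\ln(k+L)+O(1)$. To leading order, a planar type B device can therefore obtain the full scalability benefit of high-rate coding.

Fidelity does change the leading term, since

$$s_{\min,B}/s_{\min,A}\longrightarrow\beta_A/\beta_B.$$

Take the values $p_{0,A}=10^{-4}$, $p_{0,B}=10^{-3}$ and $p_{\rm th}=10^{-2}$ from [3]. The limit is $2$ under the power law and $11$ under the logarithmic model. The advantage of type A thus survives optimization over all codes, although its size depends on the model.

These gains concern feasibility at large sizes. The constant $C$ is very large, and we do not claim smaller numerical requirements for the particular catalysts in [3]. Nor do we claim a shorter runtime where the surface code is already feasible.

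## 5. Conclusion

This work determined, up to a constant factor, how many qubits fault tolerance requires on local hardware, and applied the answer to finite scalability. The main findings are:

- Universal computation on a noisy line needs only $(1+\eta)k+O(\ln(V/\varepsilon))$ qubits, with polylogarithmic slowdown.
- This count is optimal up to a constant factor, even with unrestricted connectivity.
- Under Assumption S, the minimum scalability is $(1+o(1))\ln(k+L)/\beta$, whereas the surface code alone needs at least $(1-o(1))\ln(kL^2)/\beta$.
- At a given threshold, the base error rate sets the leading coefficient, and connectivity affects only lower-order terms.

Future work could reduce the constants and the exponent 14, and replace the lookup tables with a structured decoder. It also remains open whether an outer code matched to the likely failures of small patches helps at the size of present catalyst instances.

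## Data availability

No numerical data were generated.
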